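\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\loc}{\mathrm{loc}}

\title{Nonlinear Kelvin waves on columnar vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

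\begin{document}

\begin{abstract}
We show that the helical vibrations of a vortex column, found by Kelvin at the linear level, persist for the three-dimensional Euler equations. The column may carry an axial flow, and its vorticity may be smooth or have jumps. Every non-axisymmetric, non-resonant mode without a critical layer in the core is tangent to a curve of exact travelling waves. For monotone columns, including the Rankine and Lamb--Oseen vortices, the leading modes are never resonant, and each of the others is resonant only at a discrete set of wavenumbers. The proof is by bifurcation. The stream function is governed by the elliptic operator of a lake of unbounded depth, which we handle as a perturbation of the Laplacian. The spectrum is not explicit, and we control it through its monotonicity with respect to the depth.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

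\subsection{Questions of interest}
This paper deals with travelling waves of the incompressible Euler equations in $\R^3$,
\begin{equation}\label{Euler}
\begin{cases}
\partial_tu+u\cdot\nabla u+\nabla p=0,\\
\div u=0.
\end{cases}
\end{equation}
Here $u$ is the velocity and $p$ is the pressure. We write $x=(x_1,x_2,z)$ and $x^\perp=(-x_2,x_1,0)$, and we use cylindrical coordinates $(r,\theta,z)$. Radial profiles are regarded as functions of
\[
s=r^2/2,
\]
and a prime always means $d/ds$. Any two profiles $\Omega$ and $W$ define a stationary solution, called a \emph{columnar vortex},
\begin{equation}\label{column}
U=\Omega(s)\,x^\perp+W(s)\,e_z,\qquad \curl U=\zeta e_z-W'x^\perp,\qquad \zeta=(2s\Omega)'.
\end{equation}
The standard examples with $W=0$ are the Rankine vortex $\zeta=2\cdot\mathbf 1_{\{r<1\}}$, the Lamb--Oseen vortex $\zeta=2e^{-r^2}$ and the Kaufmann--Scully vortex $\zeta=2(1+r^2)^{-2}$. The Batchelor vortex is the Lamb--Oseen vortex with an axial jet $W=W_0e^{-r^2}$.

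In 1880 Kelvin \cite{K} linearized \eqref{Euler} at the Rankine vortex and looked for solutions proportional to $e^{i(m\theta+kz-\omega t)}$. For $k>0$ he obtained the dispersion relation
\begin{equation}\label{Kelvin}
\frac{J_m'(\beta)}{\beta J_m(\beta)}+\frac{K_m'(k)}{kK_m(k)}=\frac{2m}{(\omega-m)\beta^2},\qquad
\beta^2=k^2\Big(\frac4{(\omega-m)^2}-1\Big),
\end{equation}
where, exceptionally, the primes are the ordinary derivatives of the Bessel functions; see also \cite{S}. It has infinitely many roots $\omega$ for each $m$ and $k$. These \emph{Kelvin waves} are basic objects in the dynamics of vortex tubes, and their linear theory is well developed. We refer to Howard and Gupta \cite{HG} for general columns, to \cite{FSJ} for the Lamb--Oseen vortex, and to Gallay and Smets \cite{GS} for a rigorous spectral analysis. The problem we address is whether these infinitesimal waves come from exact waves of permanent form.

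For $k=0$ the flow is planar, and the answer is classical. Kelvin's modes of the Rankine vortex give rise to the V-states computed by Deem and Zabusky \cite{DZ} and constructed by Burbea \cite{B}; see also \cite{HMV}, and \cite{CCG,GHM} for non-uniform vorticities. Hmidi, Houamed, Roulley and Zerguine \cite{HHRZ} extended this theory to the lake equation, whose stream function is given by the operator $\div(b^{-1}\nabla\,\cdot)$ with a radial depth $b$. They regard this operator as a regular perturbation of the Laplacian, and they verify the hypotheses of bifurcation theory without a formula for the spectrum. That is the idea on which the present paper is built.

For $k\ne0$ the closest result is due to Cao, Fan, Li and Qin \cite{CFLQ}. They construct helical vortex patches near circular ones, as predicted by Lucas and Dritschel \cite{LD}. Their flows are \emph{without swirl}: the velocity is orthogonal to the helices of symmetry, and \eqref{Euler} reduces to a transport equation \cite{ET}. For a column this condition forces $mW'=k\zeta$. It therefore excludes the Rankine and Lamb--Oseen vortices, and it removes the restoring force responsible for the infinitely many roots of \eqref{Kelvin}. Other known helical solutions belong to different regimes. They include the explicit waves on a rigidly rotating fluid of \cite{D}, the thin helical filaments of \cite{DDMW,AMY}, and the stationary flows supported near a helix of \cite{PW}. To our knowledge, the nonlinear existence of the waves \eqref{Kelvin} with $m\ge1$, and of their counterparts on the Lamb--Oseen vortex, has remained open.

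\subsection{Main results}
We first describe the columns that we allow and define their modes.

\subsubsection*{Conditions on the column}
Throughout the paper $U\not\equiv0$, and the following two conditions hold.
\begin{itemize}
\item (Piecewise regularity) There is a finite, possibly empty, set $\cJ\subset(0,\infty)$ such that
\begin{equation}\tag{H1}\label{H1}
\Omega,W\in C([0,\infty))\ \text{ are $C^\infty$ on the closure of each component of } [0,\infty)\setminus\cJ .
\end{equation}
\item (Decay) We have $W(s)\to0$ as $s\to\infty$ and, for all $j\ge0$ and $s\notin\cJ$,
\begin{equation}\tag{H2}\label{H2}
|\partial_s^j\zeta(s)|+|\partial_s^jW'(s)|\le C_j(1+s)^{-2-j}.
\end{equation}
\end{itemize}
The \emph{core} $\cS\subset[0,\infty)$ is the support of $|\zeta|+|W'|$. We may assume that $\cJ\subset\cS$.

\subsubsection*{Kelvin modes}
Given an integer $m\geq1$, a wavenumber $k>0$ and a frequency $\omega\in\R$, put
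\begin{equation}\label{coeff}
b=m^2+2k^2s,\qquad \sigma=\omega-m\Omega-kW,\qquad Z=-m\zeta-2ksW',\qquad \Phi=2\Omega\zeta .
\end{equation}
The triple $(m,k,\omega)$ is \emph{admissible} if $\inf_\cS|\sigma|>0$, that is, if there is no critical layer in the core. Outside $\cS$, quotients by $\sigma$ have vanishing numerators and are set equal to zero. For an admissible triple we consider the eigenvalue problem
\begin{equation}\label{HG}
-\Big(\frac{2s}b\vp'\Big)'+P\vp=\frac{\mu}{2s}\vp,\qquad
P=\frac1\sigma\Big(\frac Zb\Big)'-\frac{2k\Omega\,(k\zeta-mW')}{b\sigma^2},
\end{equation}
in the space
\[
\cH=\Big\{\vp:\ \int_0^\infty\Big(\frac{s}{1+s}\vp'^2+\frac{\vp^2}{s}\Big)ds<\infty\Big\}.
\]
The potential $P$ may have Dirac masses on $\cJ$. For $\mu=-1$, \eqref{HG} is the Howard--Gupta equation \cite{HG,GS} for a normal mode with radial velocity $r^{-1}\vp(s)e^{i(m\theta+kz-\omega t)}$. Accordingly, an admissible triple is called a \emph{Kelvin mode} if $-1$ is an eigenvalue. For the Rankine vortex this is Kelvin's condition \eqref{Kelvin}.

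A Kelvin mode is \emph{non-resonant} if none of its harmonics $(nm,nk,n\omega)$, $n\geq2$, is a Kelvin mode. Passing to the $n$-th harmonic divides the left side of \eqref{HG} by $n^2$. Thus non-resonance means that none of the numbers $-n^2$, $n\ge2$, is an eigenvalue.

Our first result applies to all columns.

\begin{thm}\label{thm1}
Assume \eqref{H1} and \eqref{H2}. Let $(m,k,\omega)$ be a non-resonant Kelvin mode, with real eigenfunction $\vp$. For all small $|\eps|$ there are numbers
\[
k_\eps=k+O(\eps^2),\qquad c_\eps=\omega/k+O(\eps^2),
\]
and a Lipschitz vector field $u_\eps$ on $\R^3$ such that $u_\eps(x-c_\eps te_z)$ solves \eqref{Euler}. The cylindrical components of $u_\eps$ depend only on $s$ and, $2\pi$-periodically, on $\tau=m\theta+k_\eps z$. Moreover:
\begin{enumerate}
\item Uniformly on $\R^3$,
\[
u_\eps=U+O(\eps),\qquad r\,u_\eps\cdot e_r=-\eps\vp(s)\sin\tau+O(\eps^2).
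\]
\item We have $u_\eps\to0$ as $r\to\infty$, and $|\curl u_\eps|\lesssim(1+r)^{-3}$. If $\cS$ is bounded, then $u_\eps$ is irrotational for large $r$.
\item If $\cJ=\emptyset$, then $u_\eps$ is smooth and $\|u_\eps-U\|_{C^j(\R^3)}\le C_j|\eps|$ for every $j$. If $\Omega$ and $W$ are real-analytic on $[0,\infty)$, then $u_\eps$ is real-analytic.
\item In general, $u_\eps$ is smooth away from, and up to each side of, the $C^\infty$ surfaces
\[
s=s_i-\eps\,\frac{\vp(s_i)}{\sigma(s_i)}\cos\tau+O(\eps^2),\qquad s_i\in\cJ .
\]
\end{enumerate}
\end{thm}

\begin{rem}
By helical symmetry, each of these waves also rotates uniformly about the axis, with angular velocity $k_\eps c_\eps/m$. The theorem requires no stability or monotonicity of the column, and no transversality condition. A dilation of space makes the axial period exactly $2\pi/k$.
\end{rem}

The second result shows that the hypothesis of Theorem \ref{thm1} holds for almost all modes of the classical vortices. We call the column \emph{monotone} if $W=0$ and $\zeta$ is nonincreasing. Then $\zeta\geq0$, the function $\Omega$ is positive and nonincreasing, and $\cS$ is an interval with endpoints $0$ and $s_*\le\infty$. With $\Omega(\infty)=0$, the admissible frequencies are the \emph{cograde} ones, $\omega>m\Omega(0)$, and the \emph{retrograde} ones, $\omega<m\Omega(s_*)$.

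\begin{thm}\label{thm2}
Let $U$ be a monotone column satisfying \eqref{H1} and \eqref{H2}, and let $m\ge1$. The cograde $(+)$ and retrograde $(-)$ Kelvin modes form the graphs of real-analytic functions
\[
\omega_j^\pm:(k_j^\pm,\infty)\to\R,\qquad j\geq1,\qquad k_j^\pm\in[0,\infty],
\]
with the following properties.
\begin{enumerate}
\item We have $k_j^+=0$ for all $j$. For the Rankine vortex, $k_j^-=0$ for all $j$ as well. If $m=1$, then $k_1^-=0$ and $\omega_1^-<0$ for every monotone column.
\item The modes $(m,k,\omega_1^\pm(k))$ are never resonant.
\item For $j\geq2$, the set $E_j^\pm$ of those $k$ for which $(m,k,\omega_j^\pm(k))$ is resonant is bounded, and it has no accumulation point in $(k_j^\pm,\infty)$.
\end{enumerate}
\end{thm}

With $E_1^\pm=\emptyset$, the two theorems answer the question raised above.

\begin{cor}\label{cor}
\begin{enumerate}
\item Let $U$ be the Rankine vortex, $m,j\geq1$ and $k\in(0,\infty)\setminus E_j^\pm$. The root $\omega_j^\pm(k)$ of \eqref{Kelvin} generates a curve of Lipschitz travelling waves. Their vorticity is $2e_z+O(\eps)$ in a smooth tube
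\[
r<1+\eps\cos(m\theta+k_\eps z)+O(\eps^2),
\]
and it vanishes outside this tube.
\item For any monotone column, every Kelvin mode $(m,k,\omega)$, resonant or not, is a limit of exact waves in the following sense. There are helical travelling waves $u_n\to U$, with wavenumbers tending to $k$ and speeds tending to $\omega/k$, and numbers $\eps_n\to0$, such that $\eps_n^{-1}r\,u_n\cdot e_r\to-\vp(s)\sin\tau$ locally uniformly in $(s,\tau)\in(0,\infty)\times\R$.
\end{enumerate}
\end{cor}

\begin{rem}
In particular, the Lamb--Oseen vortex carries real-analytic bending waves ($m=1$, $\omega<0$) of every wavelength. They are arbitrarily close to the column in every $C^j$ norm and never relax to an axisymmetric flow. Lemma \ref{edge} below also gives a non-resonant mode of the Batchelor vortex with $W_0\geq0$, for every $m\geq1$ and $k>0$. The existence and simplicity of the linear modes of smooth, strictly monotone columns are already studied in \cite{GS}. The new content of Theorem \ref{thm2} is the control of the resonances.
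\end{rem}

\subsubsection*{Comments about the assumptions}
\begin{itemize}
\item Condition \eqref{H1} allows jumps of the vorticity, but not vortex sheets.
\item Admissibility allows $\sigma$ to vanish outside the core. This happens for many retrograde modes of the Rankine vortex. Critical layers inside the core are not covered.
\item At a resonance the kernel of the linearized operator has dimension at least two, as for Wilton ripples. We do not describe all the solutions near such a point.
\item The case $k<0$ follows by reflection in $z$. We do not treat the axisymmetric case $m=0$, in which $b$ vanishes on the axis.
\end{itemize}

\subsection{Challenges and outline of the proofs}
In the frame of the wave, a helical flow has a stream function $\psi$ which solves an equation of Grad--Shafranov type \cite{JOKF},
\[
b\,\div\big(b^{-1}\nabla\psi\big)=F(s,\psi-\psi_0),
\]
where $\psi_0$ is the stream function of the column. On the left is the operator of a lake of depth $b=m^2+k^2r^2$. Following \cite{HHRZ}, we split it into the Laplacian and a lower-order term. Their results do not apply directly, because our depth is unbounded and the swirl makes the right side depend on $\psi$ throughout the core. Three further points need attention.

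First, the mean flow can resonate with long waves on the column. We avoid this by normalizing the radial part of $\psi$ on the axis rather than at infinity. It then solves a Cauchy problem, at the cost of a correction to the wave speed. This is done in Section \ref{sec:ell}.

Second, $F$ is discontinuous when the vorticity jumps. We straighten the level sets of $\psi$ near the jumps, by a local version of the transformation of Dubreil-Jacotin \cite{DJ}. Since $\psi_0$ need not be monotone, $F$ is only locally a function of $\psi$; a similar device is used in \cite{EFR}.

Third, the eigenvalues are not explicit, and they need not depend monotonically on the frequency. We therefore take the \emph{depth} as the bifurcation parameter, keeping $\sigma$ fixed. The quadratic form of \eqref{HG} can be written so that $b$ occurs only once, in front of a square; this is the classical expression in terms of the Lagrangian displacement, compare \cite{FR}. Transversality is then automatic, and Theorem \ref{thm1} follows in Section \ref{sec:waves}. In Section \ref{sec:mono} the same formula lets us follow each branch of modes to $k=\infty$, where no resonance is possible. Analyticity then gives Theorem \ref{thm2}.

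We write $\T=\R/2\pi\mathbb Z$. The symbol $\lesssim$ hides constants which may depend on the column and on the mode. Standard elliptic estimates are taken from \cite{GT}.

\section{On an elliptic problem with unbounded depth}\label{sec:ell}

\subsection{Functional framework}
Fix $m\ge1$ and $k>0$, and let $\kappa$ be close to $k$. A function is \emph{helical} if it depends only on $s$ and, $2\pi$-periodically, on $\tau=m\theta+\kappa z$. With the variable $\mathsf z=\kappa z$, such functions live on the fixed manifold $\cM=\R^2\times\T$. Put
\[
b_\kappa=m^2+2\kappa^2s,\qquad \Delta_\kappa=\partial_{x_1}^2+\partial_{x_2}^2+\kappa^2\partial_{\mathsf z}^2 .
\]
On helical functions, the operator $\cL_\kappa=b_\kappa\div(b_\kappa^{-1}\nabla\,\cdot)$ of $\R^3$ takes the forms
\begin{equation}\label{L}
\cL_\kappa\psi=\Delta_\kappa\psi-\frac{2\kappa^2r}{b_\kappa}\partial_r\psi
=b_\kappa\Big[\partial_s\Big(\frac{2s}{b_\kappa}\partial_s\psi\Big)+\frac1{2s}\partial_\tau^2\psi\Big].
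\end{equation}
We drop the index when $\kappa=k$.

All the spaces below consist of helical functions which are even in $\tau$. Let
\[
Y=L^2(\cM)\cap L^4(\cM),\qquad X=X_0\oplus X_1 .
\]
Here $X_1$ is the subspace of $H^2(\cM)\cap W^{2,4}(\cM)$ of functions with zero mean in $\tau$. The space $X_0$ consists of the radial functions $\eta\in W^{2,4}_\loc$ with $\eta(0)=0$ and $\cL\eta\in Y$, and it is normed by $\|\cL\eta\|_Y$. The component of $\eta\in X$ in $X_0$ is denoted by $\bar\eta$.

\subsection{A priori bounds and invertibility}

\begin{prop}\label{prop:ell}
The space $X$ is a Banach space, and the following assertions hold.
\begin{enumerate}
\item The operator $\cL:X\to Y$ is an isomorphism.
\item The space $X$ embeds continuously in $W^{2,4}_\loc$, and
\begin{equation}\label{bounds}
|\eta|\lesssim(1+s)\|\eta\|_X,\qquad |\nabla\eta|\lesssim(1+r)\|\eta\|_X,\qquad |\nabla(\eta-\bar\eta)|\lesssim\|\eta\|_X .
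\end{equation}
The limit $\ell(\eta)=\lim_{s\to\infty}\bar\eta'(s)$ exists and defines a bounded functional on $X$.
\item The map $\kappa\mapsto\cL_\kappa$ is smooth, with values in the bounded operators from $X$ to $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
The operator $\cL$ commutes with the mean in $\tau$, so we treat the two components separately.

Let $g\in Y$ be radial. By \eqref{L}, the only radial $C^1$ solution of $\cL\eta=g$ with $\eta(0)=0$ is given by
\[
\eta'(s)=\frac{b(s)}{2s}\int_0^s\frac{g}{b}.
\]
H\"older's inequality gives $\int_0^s|g|/b\lesssim\min\{1,s^{3/4}\}\|g\|_Y$. Hence $\eta$ is indeed $C^1$ on $\R^2$, it satisfies \eqref{bounds}, and $\ell(\eta)=k^2\int_0^\infty g/b$. Interior estimates give the bound in $W^{2,4}_\loc$.

Now let $g\in Y$ have zero mean. Its frequencies in $\mathsf z$ do not vanish, so the Fourier transform gives a unique zero-mean solution $\eta\in H^2$ of $\Delta_k\eta=g$. By uniqueness, $\eta$ is helical and even. Since $H^2\subset L^4$, the $L^4$ estimate for $1-\Delta_k$ shows that $\eta\in X_1$. Thus $\Delta_k$ is an isomorphism from $X_1$ onto the zero-mean part of $Y$.

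The first-order term in \eqref{L} has smooth coefficients which tend to zero at infinity. It is therefore compact from $X_1$ to $Y$, and $\cL$ has index zero on the zero-mean functions. If $\eta\in X_1$ and $\cL\eta=0$, multiplication by $\eta/b$ gives $\nabla\eta=0$, so $\eta=0$. This proves (1). The bounds \eqref{bounds} on $X_1$ follow from the embedding $W^{2,4}\subset C^1$, and (2) is proved.

Finally,
\[
\cL_\kappa-\cL=(\kappa^2-k^2)\Big(\partial_{\mathsf z}^2-\frac{2m^2r}{b\,b_\kappa}\partial_r\Big).
\]
The last coefficient and its $\kappa$-derivatives are $O((1+r)^{-3})$. Since $(1+r)^{-2}\in Y$, assertion (3) follows from \eqref{bounds}.
\end{proof}

\section{Helical travelling waves}\label{sec:waves}

This section contains the proof of Theorem \ref{thm1}. The triple $(m,k,\omega)$ is admissible throughout.

\subsection{Stream function formulation}\label{sec:stream}
Helical functions with $\kappa=k$ are constant along the vector field
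\[
\xi=kx^\perp-me_z,\qquad |\xi|^2=b .
\]
We begin with the classical reduction of \cite{JOKF}, in the form that we need.

\begin{lem}\label{lem:GS}
Let $\psi\in W^{2,4}_\loc$ and $C,B\in W^{1,\infty}_\loc$ be helical. Assume that, for some locally bounded functions $\alpha$ and $\beta$, we have almost everywhere
\begin{equation}\label{GS}
\nabla C=\alpha\nabla\psi,\qquad\nabla B=\beta\nabla\psi,\qquad \cL\psi=b\beta-\alpha C+\frac{2mk}bC .
\end{equation}
Then
\begin{equation}\label{v}
v=\frac{C\xi+\xi\times\nabla\psi}{b}
\end{equation}
is a stationary solution of \eqref{Euler} with pressure $B-|v|^2/2$, and $\curl v=\beta\xi-\alpha v$.
\end{lem}

\begin{proof}
Formula \eqref{v} is equivalent to the three relations
\begin{equation}\label{comp}
v_r=\frac{\partial_\tau\psi}r,\qquad \frac mrv_\theta+kv_z=-\partial_s\psi,\qquad krv_\theta-mv_z=C .
\end{equation}
They give $\div v=0$. They also show that $w=\curl v$ satisfies
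\[
w_r=-\frac{\partial_\tau C}r,\qquad\frac mrw_\theta+kw_z=\partial_sC .
\]
Next, $v\times\xi=\nabla\psi$, $\curl\xi=2ke_z$ and $v_z=-(mC+2ks\,\partial_s\psi)/b$. Therefore
\[
\xi\cdot w=\div(v\times\xi)+v\cdot\curl\xi=\Delta\psi+2kv_z=\cL\psi-\frac{2mk}bC=b\beta-\alpha C .
\]
Comparison with \eqref{comp} yields
\[
w=\frac{(b\beta-\alpha C)\xi-\xi\times\nabla C}{b}=\beta\xi-\alpha v .
\]
Hence $v\times w=\beta\nabla\psi=\nabla B$, which is the stationary momentum equation.
\end{proof}

In the frame moving with speed $\omega/k$, the column becomes $v_0=U-(\omega/k)e_z$. It has the form \eqref{v}, with stream function, swirl and Bernoulli function given by
\[
\psi_0=\int_0^s\sigma,\qquad C_0=2ks\Omega-m\Big(W-\frac\omega k\Big),\qquad B_0'=\Omega\zeta+\Big(W-\frac\omega k\Big)W' .
\]
We have $C_0'=k\zeta-mW'$, and direct substitution gives
\begin{gather}
2s\sigma'=Z+2m\Omega,\qquad \cL\psi_0=Z+\frac{2mk}bC_0,\qquad bB_0'-C_0C_0'=\sigma Z,\label{id1}\\
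mC_0'+kZ=-bW',\qquad kB_0'-\Omega C_0'=-\sigma W' .\label{id2}
\end{gather}
We extend $\Omega$ and $W$ smoothly to small negative $s$. The extension is taken constant if $0\notin\cS$, and analytic if the profiles are analytic. The last identity in \eqref{id1} is algebraic, so it remains valid there.

We now assign to each value of the stream function a label $S$, namely the value of $s$ at which the column takes it. Let $d(s)=\operatorname{dist}(s,\cS)/(1+s)$, and let $I_s$ be the interval $|S-s|\le d_0(1+s)$. The function $(1+s)\sigma'$ is bounded. Hence, for small $d_0>0$, $|\sigma|$ has a uniform positive lower bound on $I_s$ whenever $d(s)\le2d_0$. For small $h_0>0$ and $|h|\le h_0(1+s)$, we may therefore define $S(s,h)\in I_s$ by
\[
\psi_0\big(S(s,h)\big)=\psi_0(s)+h\quad\text{if }d(s)<2d_0,\qquad S(s,h)=s\quad\text{otherwise}.
\]
Note that $|S(s,h)-s|\lesssim|h|$. Finally, we set
\begin{equation}\label{f}
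f(s,S)=Z(S)+2k^2(s-S)\frac{B_0'(S)}{\sigma(S)}+\frac{2mk}{b(s)}C_0(S),\qquad F(s,h)=f\big(s,S(s,h)\big).
\end{equation}

\begin{lem}\label{lem:F}
\begin{enumerate}
\item Let $\psi\in W^{2,4}_\loc$ be helical, with $|\psi-\psi_0|\le h_0(1+s)$ and
\begin{equation}\label{main}
\cL\psi=F(s,\psi-\psi_0).
\end{equation}
Put $S=S(s,\psi-\psi_0)$ and $C=C_0(S)$. Then \eqref{v} is a stationary solution of \eqref{Euler}, and
\begin{equation}\label{vort}
\curl v=\frac{B_0'(S)\,\xi-C_0'(S)\,v}{\sigma(S)} .
\end{equation}
\item Outside any given neighborhood of $\cJ$, and for $h_0$ small enough, $F$ is smooth and
\begin{equation}\label{symbol}
|\partial_s^i\partial_h^jF(s,h)|\lesssim_{i,j}(1+s)^{-1-i-j}.
\end{equation}
The function $C_0(S(s,h))$ satisfies the same bounds with $(1+s)^{-i-j}$ on the right.
\item For $s\notin\cJ$ we have $F(s,0)=\cL\psi_0$ and $\partial_hF(s,0)=bP$.
\end{enumerate}
\end{lem}

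\begin{proof}
If $d(s)>d_0$, the interval $I_s$ does not meet $\cS$. On it, $C_0$ and $B_0$ are constant and $Z=0$. So $C_0(S)$, $B_0(S)$ and $F$ do not depend on which definition of $S$ is used, and nothing singular happens at $d=2d_0$.

(1) Let $B=B_0(S)$. Where $d>d_0$, the functions $C$ and $B$ are locally constant. Where $d<2d_0$, they are locally Lipschitz, piecewise smooth functions of $\psi$. Thus the first two equations in \eqref{GS} hold with
\[
\alpha=C_0'(S)/\sigma(S),\qquad\beta=B_0'(S)/\sigma(S).
\]
Since $b(s)=b(S)+2k^2(s-S)$, the last identity in \eqref{id1} shows that the third equation in \eqref{GS} is \eqref{main}. Lemma \ref{lem:GS} applies.

(2) Say that a function has order $a$ if its $j$-th derivative is $O((1+s)^{a-j})$ for all $j$. By \eqref{H2}, the functions $\psi_0$, $C_0$, $Z$ and $B_0'$ have orders $1$, $0$, $-1$ and $-2$. Where $d<2d_0$, the lower bound on $|\sigma|$ shows that $S$ has order $1$ in $(s,h)$. The bounds follow from \eqref{f}.

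(3) The first claim is contained in \eqref{id1}. For the second, both sides vanish outside $\cS$. On $\cS$ we have
\[
\sigma\,\partial_hF(s,0)=Z'-\frac{2k^2B_0'}\sigma+\frac{2mkC_0'}b,\qquad
\sigma bP=Z'-\frac{2k^2Z}b-\frac{2k\Omega C_0'}\sigma .
\]
By \eqref{id2}, the difference of these expressions is $2kW'-2kW'=0$.
\end{proof}

\subsubsection*{The bifurcation parameter}
For $\kappa$ close to $k$, we apply the preceding construction to the triple $(m,\kappa,\omega)$ and the column
\begin{equation}\label{Ukappa}
U_\kappa=\Omega\,x^\perp+\frac k\kappa\,W e_z .
\end{equation}
The product of the wavenumber and the axial velocity is unchanged. Hence $\sigma$, $Z$, $\Phi$, $\psi_0$ and the label $S(s,h)$ do not depend on $\kappa$. The other quantities depend smoothly on $\kappa$ and will carry it as an index. The bounds \eqref{symbol} also hold for all $\kappa$-derivatives of $F_\kappa$.

\subsection{Spectral analysis}
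Problem \eqref{HG} is associated with the quadratic form and the norm
\[
\cQ(\vp)=\int_0^\infty\frac{2s}b\vp'^2\,ds+\int_0^\infty\vp^2P,\qquad \|\vp\|^2=\int_0^\infty\frac{\vp^2}{2s}\,ds .
\]
At a point $s_i\in\cJ$, equation \eqref{HG} means that $\vp$ is continuous and
\begin{equation}\label{jump}
\Big[\frac{2s}b\vp'\Big]=\frac{[Z]}{b\sigma}\,\vp,
\end{equation}
where brackets denote the jump. In particular, uniqueness for the Cauchy problem holds across $\cJ$.

\begin{prop}\label{prop:spec}
\begin{enumerate}
\item For every $\vp\in\cH$,
\begin{equation}\label{square}
\cQ(\vp)=\int_0^\infty\Big[\frac{2s}b\Big(\vp'-\frac{Z}{2s\sigma}\vp\Big)^2-\frac{\Phi}{\sigma^2}\,\frac{\vp^2}{2s}\Big]ds .
\end{equation}
In particular, $\cQ(\vp)\ge-\sup(\Phi/\sigma^2)\,\|\vp\|^2$.
\item The negative spectrum of \eqref{HG} consists of isolated simple eigenvalues.
\item If $\vp$ is an eigenfunction for $\mu=-1$, then $\vp\cos\tau$ is smooth near the axis, and $\vp$ and its first two derivatives decay exponentially in $r$.
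\item The forms $\cQ_\kappa$ of the family \eqref{Ukappa} satisfy $\partial_\kappa\cQ_\kappa(\vp)<0$ for every $\vp\in\cH\setminus\{0\}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By density, we may take $\vp\in C_c^\infty(0,\infty)$. Expand the square and integrate the term $-Z(b\sigma)^{-1}(\vp^2)'$ by parts. The coefficient of $\vp^2$ becomes
\[
\frac1\sigma\Big(\frac Zb\Big)'-\frac{Z\sigma'}{b\sigma^2}+\frac{Z^2}{2sb\sigma^2}-\frac{\Omega\zeta}{s\sigma^2}
=\frac1\sigma\Big(\frac Zb\Big)'-\frac{\Omega\,(mZ+b\zeta)}{sb\sigma^2},
\]
by the first identity in \eqref{id1}. Since $mZ+b\zeta=2ks(k\zeta-mW')$, this equals $P$.

(2) Apart from finitely many Dirac masses, $P$ is $O((1+s)^{-3})$. Hence $sP\to0$ at both ends of $(0,\infty)$. Moreover, $\cH$ embeds compactly in the continuous functions on any compact subinterval. So $\int\vp^2P$ is a compact form on $\cH$, and the negative spectrum is discrete.

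For two eigenfunctions with the same eigenvalue, the Wronskian $\frac{2s}b(\vp_1\vp_2'-\vp_1'\vp_2)$ is constant. By the Cauchy--Schwarz inequality it is integrable against $ds/s$ near $0$. It therefore vanishes, and the eigenvalue is simple.

(3) The function $\vp\cos\tau$ belongs to $H^1_\loc$ and solves $(\cL-bP)(\vp\cos\tau)=0$ away from the axis. The axis has zero capacity, so the equation holds across it, and the solution is smooth there. For large $r$ the equation reads
\[
\partial_r^2\vp+O(r^{-1})\,\partial_r\vp=\big(k^2+O(r^{-2})\big)\vp .
\]
Every solution thus grows or decays exponentially, and membership in $\cH$ excludes growth.

(4) In \eqref{square}, only $b$ depends on $\kappa$. Therefore
\[
\partial_\kappa\cQ_\kappa(\vp)=-\int_0^\infty\frac{8\kappa s^2}{b_\kappa^2}\Big(\vp'-\frac{Z}{2s\sigma}\vp\Big)^2ds .
\]
If this vanishes, then $\vp'=Z\vp/(2s\sigma)$. The coefficient is integrable at infinity, so either $\vp\equiv0$ or $\vp$ has a nonzero limit. The second alternative is impossible in $\cH$.
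\end{proof}

\subsection{Regularity analysis}
We now turn \eqref{main} into a smooth equation on $X$. For each $s_i\in\cJ$, choose a smooth cutoff $0\le\chi_i(s)\le1$ which equals $1$ near $s_i$. The supports are taken to be small disjoint intervals in $\{s>0,\ d<d_0\}$. Put
\[
\chi=\sum_i\chi_i,\qquad\gamma=\sum_i\frac{\chi_i}{\sigma(s_i)},\qquad\varrho=\gamma\sigma+1-\chi .
\]
The function $\varrho$ is positive, Lipschitz and piecewise smooth. It equals $1$ on $\cJ$ and outside the support of $\chi$.

For small $\eta\in X$, the map $T_\eta(s,\theta,\mathsf z)=(s-\gamma\eta,\theta,\mathsf z)$ is a $C^1$ diffeomorphism of $\cM$ of class $W^{2,4}_\loc$. We define $\psi\in W^{2,4}_\loc$ by
\begin{equation}\label{hodo}
\psi\circ T_\eta=\psi_0+(1-\chi)\eta .
\end{equation}
If $\cJ=\emptyset$, this is simply $\psi=\psi_0+\eta$. By \eqref{hodo}, the label of $\psi$ at the point $T_\eta(s,\theta,\mathsf z)$ is $S(s,(1-\chi)\eta)$. Thus \eqref{main}, with wavenumber $\kappa$, is equivalent to $\cF(\kappa,\eta)=0$, where
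\begin{equation}\label{cF}
\cF(\kappa,\eta)=(\cL_\kappa\psi)\circ T_\eta-f_\kappa\big(s-\gamma\eta,\ S(s,(1-\chi)\eta)\big).
\end{equation}

\begin{prop}\label{prop:reg}
The map $\cF$ is of class $C^\infty$ from a neighborhood of $(k,0)$ in $\R\times X$ to $Y$, and $\cF(\kappa,0)=0$. In the sense of distributions,
\begin{equation}\label{lin}
d_\eta\cF(\kappa,0)\eta=(\cL_\kappa-b_\kappa P_\kappa)(\varrho\eta).
\end{equation}
Moreover, $d_\eta\cF(k,0):X\to Y$ is a Fredholm operator of index zero.
\end{prop}

\begin{proof}
The expression \eqref{cF} is invariant under translations and reflections in $\tau$, so it preserves the symmetries. It vanishes at $\eta=0$ by Lemma \ref{lem:F}.

Outside the support of $\chi$, it equals
\[
\cL_\kappa\eta-F_\kappa(s,\eta)+F_\kappa(s,0).
\]
By \eqref{symbol} and Taylor's formula, $(\kappa,\eta)\mapsto(1+s)F_\kappa(s,\eta)$ is smooth with values in $L^\infty$ when $\eta/(1+s)$ ranges in a small ball of $L^\infty$. Since $(1+s)^{-1}\in Y$, Proposition \ref{prop:ell} gives the smoothness of this part.

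Consider now a compact neighborhood of the support of $\chi$. Where $\chi=1$, the second argument of $f_\kappa$ in \eqref{cF} is $s$, which does not depend on $\eta$. Where $\chi\neq1$, this argument stays away from $\cJ$. So the jumps of $f_\kappa$ are never differentiated. By the chain rule in the variables $(s,\tau)$,
\begin{equation}\label{quasi}
\cF(\kappa,\eta)=A(\kappa,s,\eta,\nabla\eta):\nabla^2\eta+A_0(\kappa,s,\eta,\nabla\eta).
\end{equation}
The functions $A$ and $A_0$ are smooth in $(\kappa,\eta,\nabla\eta)$ and piecewise smooth in $s$, with bounded derivatives on each piece. The matrix $A$ involves $\psi_0$ only through $\sigma$, so it is continuous in $s$. Since $W^{2,4}\subset C^1$ locally, \eqref{quasi} is a smooth map into $L^4$. This proves the first assertion.

Differentiating \eqref{hodo} at $\eta=0$, we find that the variation of $\psi$ is $(\gamma\sigma+1-\chi)\eta=\varrho\eta$. As $\psi_0$ solves \eqref{main}, the variation of the outer map $T_\eta$ contributes nothing. Lemma \ref{lem:F}(3) then gives \eqref{lin} away from $\cJ$. Near $s_i\in\cJ$ we have $\varrho\eta=\sigma\eta/\sigma(s_i)$, with $\eta\in C^1$ and $2s[\sigma']=[Z]$. Hence $\varrho\eta$ satisfies \eqref{jump}. The Dirac masses on the right side of \eqref{lin} therefore cancel, and \eqref{lin} holds everywhere.

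It follows that $d_\eta\cF(k,0)-\varrho\cL$ is the sum of two operators. One has first order, with bounded, compactly supported coefficients. The other is multiplication by a function which is $O((1+s)^{-2})$. Both are compact from $X$ to $Y$, by Proposition \ref{prop:ell}(2). Since $\varrho\cL$ is an isomorphism, the index is zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
We first verify the remaining hypotheses of Theorem \ref{CR}.

\begin{prop}\label{prop:CR}
Let $(m,k,\omega)$ be a non-resonant Kelvin mode with eigenfunction $\vp$. Then:
\begin{enumerate}
\item The kernel of $d_\eta\cF(k,0)$ is spanned by $\eta_*=\varrho^{-1}\vp\cos\tau$.
\item Its range is the kernel of the functional $\Lambda(g)=\int_\cM b^{-1}g\,\vp\cos\tau$.
\item We have $\Lambda\big(\partial_\kappa d_\eta\cF(k,0)\eta_*\big)\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By \eqref{jump}, the function $\vp/\varrho$ is $C^1$ across $\cJ$. Together with Proposition \ref{prop:spec}(3), this gives $\eta_*\in X_1$. By \eqref{lin}, $\eta_*$ lies in the kernel.

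Conversely, let $\eta$ be in the kernel, and write $\varrho\eta=\sum_{n\ge0}\vp_n(s)\cos n\tau$. For $n\geq1$ we have $\vp_n\cos n\tau\in H^1(\cM)$, so $\vp_n\in\cH$. By \eqref{L} and \eqref{lin}, $\vp_n$ solves \eqref{HG} with $\mu=-n^2$. Non-resonance gives $\vp_n=0$ for $n\geq2$, and simplicity gives $\vp_1\in\R\vp$. For $n=0$ we have
\[
\frac{2s}b\vp_0'(s)=\int_0^s\vp_0P,\qquad\vp_0(0)=0 .
\]
Near the origin, this implies $|\vp_0'(s)|\lesssim\sup_{[0,s]}|\vp_0|$. Hence $\vp_0$ vanishes near the origin, and then everywhere.

(2) Let $\eta\in X$, and let $\vp_1$ be the first Fourier coefficient of $\varrho\eta$. Denote by $\cQ_\kappa(\cdot,\cdot)$ and $\langle\cdot,\cdot\rangle$ the bilinear forms of $\cQ_\kappa$ and $\|\cdot\|^2$. Integration by parts in \eqref{lin} gives
\begin{equation}\label{pair}
\int_\cM b_\kappa^{-1}\big(d_\eta\cF(\kappa,0)\eta\big)\,\vp\cos\tau=-2\pi^2\big(\cQ_\kappa(\vp_1,\vp)+\langle\vp_1,\vp\rangle\big).
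\end{equation}
For $\kappa=k$ the right side vanishes, so the range is contained in $\ker\Lambda$. Both spaces have codimension one, by (1) and Proposition \ref{prop:reg}. They therefore coincide.

(3) Take $\eta=\eta_*$ in \eqref{pair} and differentiate at $\kappa=k$. Since $d_\eta\cF(k,0)\eta_*=0$, we obtain
\[
\Lambda\big(\partial_\kappa d_\eta\cF(k,0)\eta_*\big)=-2\pi^2\,\partial_\kappa\cQ_\kappa(\vp)\big|_{\kappa=k}.
\]
This is positive by Proposition \ref{prop:spec}(4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We apply Theorem \ref{CR} with the complement $\{\eta\in X:\int_\cM\eta\,\eta_*=0\}$. It gives a smooth curve $(k_\eps,\eta_\eps)$ of zeros of $\cF$, with $k_0=k$ and $\eta_\eps=\eps\eta_*+O(\eps^2)$ in $X$. The shift $\tau\mapsto\tau+\pi$ commutes with $\cF$, preserves the complement and sends $\eta_*$ to $-\eta_*$. By uniqueness, $k_{-\eps}=k_\eps$, and so $k_\eps=k+O(\eps^2)$.

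From now on $\kappa=k_\eps$ and $\eta=\eta_\eps$. Let $\psi$ be given by \eqref{hodo}, and let $v$ be the stationary solution of Lemma \ref{lem:F}. We put
\[
c_\eps=\frac{\omega+\ell(\eta)}{\kappa},\qquad u_\eps=v+c_\eps e_z .
\]
By Galilean invariance, $u_\eps(x-c_\eps te_z)$ solves \eqref{Euler}. Since $\ell(\eta_*)=0$, we have $c_\eps=\omega/k+O(\eps^2)$.

\emph{Proof of (1).} By \eqref{bounds}, \eqref{hodo} and the local Lipschitz continuity of $\nabla\psi_0$,
\[
|\psi-\psi_0|\lesssim|\eps|(1+s),\qquad|\nabla(\psi-\psi_0)|\lesssim|\eps|(1+r).
\]
The first bound and \eqref{H2} give $|C-C_0|\lesssim|\eps|$. Since $|\xi|/b\lesssim(1+r)^{-1}$, formula \eqref{v} yields $u_\eps=U_\kappa+O(\eps)=U+O(\eps)$.

Next, $r\,u_\eps\cdot e_r=\partial_\tau\psi$ by \eqref{comp}. Differentiating \eqref{hodo} in $\tau$ and using the last bound in \eqref{bounds}, we get
\[
(\partial_\tau\psi)\circ T_\eta=\big(\gamma\,(\partial_s\psi)\circ T_\eta+1-\chi\big)\,\partial_\tau\eta
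=\big(\varrho+O(\eps)\big)\partial_\tau\eta=-\eps\vp\sin\tau+O(\eps^2).
\]
The map $T_\eta$ moves points by $O(\eps)$, and only within the support of $\chi$, where $\vp$ is Lipschitz. This proves (1).

\emph{Proof of (2).} For large $r$ we have $\psi=\psi_0+\eta$. The functions $C$ and $\nabla(\eta-\bar\eta)$ are bounded, so \eqref{v} gives
\[
v=-(\sigma+\bar\eta')\,\frac{\kappa r^2e_z+mr\,e_\theta}{b_\kappa}+O(r^{-1})\longrightarrow-c_\eps e_z\qquad\text{as }r\to\infty .
\]
The claims on the vorticity follow from \eqref{vort} and \eqref{H2}, because $|S-s|\lesssim|\eps|(1+s)$.

\emph{Proof of (3).} Here $\cL_\kappa\eta=F_\kappa(s,\eta)-F_\kappa(s,0)$. We claim that $|\nabla^j\eta|\lesssim_j|\eps|(1+r)$ for all $j\geq1$. For $j=1$ this is \eqref{bounds}. If it holds up to order $j$, then $\eta/(1+s)$ is $O(\eps)$ in $C^j(\cM)$. By \eqref{symbol}, so is the right side of the equation. The interior $W^{j+2,4}$ estimate for $\eta-\eta(x_0)$, on the unit ball around an arbitrary point $x_0$, then gives the claim at order $j+1$.

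By Lemma \ref{lem:F}(2) and \eqref{v}, it follows that $\|u_\eps-U\|_{C^j}\lesssim_j|\eps|$. If the profiles are analytic, then $\cS=[0,\infty)$ and $F_\kappa$ is analytic. Analytic elliptic regularity \cite{M} shows that $\psi$, and hence $u_\eps$, is analytic.

\emph{Proof of (4).} The label equals $s_i$ exactly on the surface
\[
s=s_i-\eta(s_i,\tau)/\sigma(s_i),
\]
which has the stated expansion. Away from these surfaces, \eqref{main} has a smooth nonlinearity, so $\psi$ is smooth. For large $r$ the estimates in the proof of (3) still apply.

Near $s=s_i$ we use \eqref{quasi}. This equation is uniformly elliptic for small $\eps$, its leading coefficients are continuous, and it does not contain $\tau$ explicitly. The difference quotients of $\eta$ in $\tau$ solve linear equations with the same leading part, and with lower-order coefficients bounded in $L^4$. In the two variables $(s,\tau)$, interior $W^{2,4}$ estimates then give $\partial_\tau\eta\in W^{2,4}_\loc$. Differentiating again and repeating the argument, we obtain $\partial_\tau^j\eta\in W^{2,4}_\loc$ for all $j$.

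Thus the surfaces are smooth. Solving \eqref{quasi} for $\partial_s^2\eta$ shows, by induction, that $\eta$ is smooth up to each side of $s=s_i$. Since $u_\eps$ is continuous, it is Lipschitz.
\end{proof}

\section{Kelvin modes of monotone columns}\label{sec:mono}

\subsection{Dependence of the spectrum on the parameters}
Fix $m\ge1$. For admissible $(k,\omega)$, let $\mu_1\le\mu_2\le\cdots$ be the min-max values of $\cQ(\vp)/\|\vp\|^2$ on $\cH$. They are continuous in $(k,\omega)$. Where $\mu_j<0$, it is the $j$-th eigenvalue of \eqref{HG}, and it is simple by Proposition \ref{prop:spec}. The form $\cQ$ depends analytically on $(k,\omega)$ as a bounded form on $\cH$. Hence, where $\mu_j<0$, the eigenvalue and its normalized eigenfunction $\vp$ are analytic, and $\partial\mu_j=(\partial\cQ)(\vp)$; see \cite[Chapter VII]{Kato}. We also record that, by Proposition \ref{prop:spec}(1),
\begin{equation}\label{lower}
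\mu_j\geq-\sup\frac\Phi{\sigma^2},\qquad\text{so that}\qquad\mu_j>-1\ \text{ for large }|\omega| .
\end{equation}

The first lemma does not require the column to be monotone.

\begin{lem}\label{edge}
Let $k>0$ and $\omega_0=m\Omega(0)+kW(0)$, and assume that
\[
\Omega(0)\big(k\zeta(0)-mW'(0)\big)>0 .
\]
If all $\omega>\omega_0$ are admissible, then for each $j$ there is $\omega>\omega_0$ with $\mu_j(k,\omega)=-1$. The same statement holds with $\omega<\omega_0$.
\end{lem}

\begin{proof}
Take $\omega=\omega_0\pm\delta$ with $\delta>0$ small. The interval $[\delta,2\delta]$ lies in $\cS$, and on it $0<|\sigma|\lesssim\delta$. There, for some positive constants,
\[
P\le\frac{c_1}{|\sigma|}-\frac{c_2}{\sigma^2}\le-\frac{c_3}{\delta^2}.
\]
Let $g$ range over the unit sphere of a fixed $j$-dimensional subspace of $C_c^\infty(1,2)$, and put $\vp(s)=g(s/\delta)$. Then $\cQ(\vp)+\|\vp\|^2\le c_4-c_5/\delta<0$. Hence $\mu_j<-1$, and we conclude by \eqref{lower} and continuity.
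\end{proof}

From now on the column is monotone. The signs in $\omega$ below are in the spirit of the simplicity arguments of \cite{GS}.

\begin{lem}\label{signs}
At every point where $\mu_j<0$ we have $\partial_k\mu_j<0$. Moreover, at such a point, $\partial_\omega\mu_j>0$ if $\omega$ is cograde, and $\partial_\omega\mu_j<0$ if $\omega$ is retrograde.
\end{lem}

\begin{proof}
Since $W=0$, the column \eqref{Ukappa} does not depend on $\kappa$. The first claim is thus Proposition \ref{prop:spec}(4). Let $\vp$ be the normalized eigenfunction. It does not vanish identically on any interval.

In the retrograde case, $\sigma<0$ on $\cS$, and
\[
\partial_\omega P=\frac m{\sigma^2}\Big(\frac\zeta b\Big)'+\frac{2k^2\Phi}{b\sigma^3}.
\]
Both terms are nonpositive, and the second is negative near $s=0$. Therefore $\partial_\omega\mu_j=\int\vp^2\,\partial_\omega P<0$.

In the cograde case, $\sigma$ has a positive lower bound on $[0,\infty)$, so $q=\vp/\sigma\in\cH$. Freeze $q$ and $\mu=\mu_j$. By \eqref{square} and the first identity in \eqref{id1},
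\[
\cQ(\sigma q)-\mu\|\sigma q\|^2=\int_0^\infty\Big[\frac{2s}b\Big(\sigma q'+\frac{m\Omega}sq\Big)^2+\frac{|\mu|\sigma^2-\Phi}{2s}q^2\Big]ds .
\]
We differentiate this identity in $\omega$. On the left, the variation of the argument $\sigma q$ contributes nothing, because $\vp$ is an eigenfunction. After an integration by parts on the right, we obtain
\[
\partial_\omega\mu_j=\int_0^\infty\Big[\frac{4s\sigma}bq'^2+\frac{|\mu|\sigma}sq^2-2m\Big(\frac\Omega b\Big)'q^2\Big]ds .
\]
This is positive, since $\Omega/b$ is decreasing.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm2}]
A Kelvin mode is a point where $\mu_j=-1$ for some $j$. Fix $j$ and one of the two admissible half-lines. By Lemma \ref{signs}, the function $\omega\mapsto\mu_j(k,\omega)$ always crosses the value $-1$ in the same direction. It therefore takes this value at most once, at a point which we call $\omega_j^\pm(k)$. By the implicit function theorem, $\omega_j^\pm$ is analytic on an open set.

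If $\omega_j^\pm(k_0)$ exists and $k>k_0$, then $\mu_j(k,\omega_j^\pm(k_0))<-1$. By \eqref{lower}, $\omega_j^\pm(k)$ exists too, and it lies farther from the non-admissible interval. So the domain of $\omega_j^\pm$ has the form $(k_j^\pm,\infty)$, and $\pm\omega_j^\pm$ is increasing.

(1) Lemma \ref{edge} applies to the cograde frequencies of every monotone column. For the Rankine vortex it applies to the retrograde ones as well, because $\sigma=\omega-m$ on the whole core.

Now let $m=1$, and take the test function $\vp=r\Omega\in\cH$, which corresponds to a translation of the column. It satisfies $\vp'=(\zeta-\Omega)/r$. For $\omega<0$ we have $|\sigma|\ge\Omega$. By \eqref{square} and dominated convergence,
\[
\lim_{\omega\uparrow0}\big(\cQ(\vp)+\|\vp\|^2\big)=\int_0^\infty\Big(\frac{\Omega^2}b+\Omega^2-2\Omega\zeta\Big)ds
=\int_0^\infty\Omega^2\Big(\frac1b-1\Big)ds<0 .
\]
Here we used $\int\Omega\zeta=\int\Omega^2$, which follows by integration by parts. Hence $\mu_1<-1$ for some $\omega<0$. By \eqref{lower}, $\omega_1^-(k)$ exists and is negative for every $k>0$.

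(2) If $\mu_1=-1$, there is no eigenvalue below $-1$, so the mode is non-resonant.

(3) Assume that $k_j^\pm<\infty$. Along the branch, \eqref{lower} gives $\sup\Phi/\sigma^2\ge1$, so $\omega_j^\pm$ is bounded. By monotonicity, it converges to an admissible frequency $\omega_\infty$ as $k\to\infty$. Let $\sigma_\infty=\omega_\infty-m\Omega$. We claim that
\begin{equation}\label{short}
\Phi\le\sigma_\infty^2\quad\text{on }\cS\setminus\cJ .
\end{equation}
Otherwise $\Phi>\sigma_\infty^2$ on some interval in $(0,\infty)$. Take a $j$-dimensional space of test functions supported in that interval. On it, the first term of \eqref{square} tends to zero as $k\to\infty$ along the branch. Therefore
\[
\cQ(\vp)+\|\vp\|^2\longrightarrow\int_0^\infty\Big(1-\frac\Phi{\sigma_\infty^2}\Big)\frac{\vp^2}{2s}\,ds ,
\]
and the limit is negative definite. This gives $\mu_j<-1$ for large $k$, which is a contradiction. So \eqref{short} holds.

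By \eqref{short} and \eqref{lower}, we have $\mu_1(k,\omega_j^\pm(k))>-4$ for all large $k$. There is thus no resonance for large $k$, and $E_j^\pm$ is bounded.

Finally, $k\in E_j^\pm$ if and only if $\mu_i(k,\omega_j^\pm(k))=-n^2$ for some $i<j$ and $n\geq2$. Each function $k\mapsto\mu_i(k,\omega_j^\pm(k))$ is smaller than $-1$, and hence analytic on $(k_j^\pm,\infty)$. It exceeds $-4$ for large $k$, so it is not identically equal to any $-n^2$ with $n\ge2$. On a compact interval it is bounded, and it therefore takes these values only finitely many times. This completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) For the Rankine vortex, $\cJ=\{1/2\}$ and $P=0$ for $s>1/2$. If $\vp(1/2)=0$, we multiply \eqref{HG} by $\vp$ and integrate over $(1/2,\infty)$. This gives $\vp=0$ there, and then everywhere. So $\vp(1/2)\ne0$, and we may normalize $\vp(1/2)=-\sigma(1/2)$. Theorems \ref{thm1} and \ref{thm2} then give the waves and the shape of the tube. By \eqref{vort}, the vorticity vanishes outside the tube. Inside, it equals
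\[
\frac{2}{\omega-m}\big(k_\eps x^\perp-me_z-k_\eps v\big)=2e_z+O(\eps).
\]

(2) By Theorem \ref{thm2}, the given mode is a limit of non-resonant modes on the same branch. Their eigenfunctions can be chosen to converge to $\vp$ in $\cH$, and hence locally uniformly on $(0,\infty)$. We apply Theorem \ref{thm1} to the $n$-th of these modes. It suffices to choose $0<\eps_n<1/n$ so small that its terms $O(\eps_n)$ are less than $1/n$ and its terms $O(\eps_n^2)$ are less than $\eps_n/n$.
\end{proof}

\appendix
\section{The Crandall--Rabinowitz theorem}
We used the following smooth version of the theorem on bifurcation from a simple eigenvalue.

\begin{thm}[\cite{CR}]\label{CR}
Let $X$ and $Y$ be Banach spaces, and let $\cF$ be a $C^\infty$ map from a neighborhood of $(k,0)$ in $\R\times X$ to $Y$. Assume that:
\begin{enumerate}
\item $\cF(\kappa,0)=0$ for all $\kappa$ near $k$;
\item the kernel of $d_\eta\cF(k,0)$ is spanned by a vector $\eta_*\ne0$, and its range is closed and has codimension one;
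\item $\partial_\kappa d_\eta\cF(k,0)\eta_*$ does not belong to this range.
\end{enumerate}
Let $X'$ be a closed complement of $\R\eta_*$. Then there are smooth maps $\eps\mapsto k_\eps\in\R$ and $\eps\mapsto w_\eps\in X'$, defined near $0$, with $k_0=k$ and $w_0=0$, which have the following property. Near $(k,0)$, the zeros of $\cF$ are exactly the points $(\kappa,0)$ and the points $(k_\eps,\eps\eta_*+\eps w_\eps)$.
\end{thm}

\end{document}
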